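\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\Vir}{\mathrm{Vir}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\adj}{adj}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\sect}[1]{\refstepcounter{section}\bigskip
\begin{center}\bf\S\thesection. #1\end{center}}

\begin{document}

\begin{center}
{\large\bf Simple Lie algebras of finite growth with an inner\\
grading of higher rank are of Cartan type}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
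\end{center}

\begin{abstract}
Let $L$ be a simple complex Lie algebra with an ad-diagonalizable element whose eigenspaces are finite dimensional and whose eigenvalues generate a group of finite rank $n$. We prove that if $L$ has finite growth, then $L$ is either finite dimensional or of Cartan type, that is, a dense subalgebra of one of the Lie algebras $\mathbf W_m$, $\mathbf S_m$, $\mathbf H_m$, $\mathbf K_m$ of formal vector fields. For gradings by $\Z$ this is part of Mathieu's solution of Kac's conjecture. Here $n$ is arbitrary and the multiplicities may be unbounded. The same conclusion holds with no assumption on the growth of $L$, provided that $L$ has one nontrivial Harish-Chandra module of finite growth.
\end{abstract}

\sect{Introduction}

The Virasoro algebra and its relatives are unusual among infinite dimensional Lie algebras in having very small representations. For an additive subgroup $G\ne0$ of $\C$, the generalized Virasoro algebra $\Vir[G]$, taken modulo its center, has a basis $\{d_\alpha\mid\alpha\in G\}$ with
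$$[d_\alpha,d_\beta]=(\beta-\alpha)d_{\alpha+\beta}.$$
It is simple, it is graded by the eigenvalues of its own element $d_0$, and it has modules whose weight spaces are all $1$-dimensional.

The irreducible Harish-Chandra modules over $\Vir[G]$ were classified by Mathieu [M1] for $G=\Z$, by Lu and Zhao [LZ] for $G\cong\Z^n$, and by Guo, Lu and Zhao [GLZ] for all $G$. Related classifications were later obtained for vector fields on a torus [BF], for generalized Witt algebras [LX] and, in the uniformly bounded case, for lattice Lie algebras of Witt type [BI]. All these Lie algebras consist of vector fields. This raises the converse question: \emph{which simple Lie algebras have Harish-Chandra modules of polynomial growth?}

For the adjoint module this is a case of the classical problem of describing the simple graded Lie algebras of finite growth. For gradings by $\Z$ that problem was posed and partly solved by Kac [K1], and it was settled by Mathieu [M2]. For gradings by $\Z^n$ with $n\ge2$, the results known to us need strong additional hypotheses. Iohara and Mathieu [IM], answering a question of Gelfand and Kirillov, treated the case where every homogeneous component has dimension exactly one. Mathieu [M3] treated algebras satisfying a Noetherian condition. In rank one, Chen, Liu and Yang [CLY] recently classified the simple Lie superalgebras which contain the centerless Virasoro algebra and have bounded multiplicities.

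In this paper we consider inner gradings of any finite rank. These are the gradings given, as for $\Vir[G]$, by the eigenvalues of an element of the algebra. Our main result (Theorem \ref{main}) is the following.

\begin{quote}\it
Let $L$ be an infinite dimensional simple Lie algebra with an inner grading of finite rank whose components are finite dimensional. If $L$ has finite growth, or more generally if some nontrivial Harish-Chandra $L$-module has finite growth, then $L$ is of Cartan type.
\end{quote}

We do not assume bounded multiplicities, finite generation, an invariant form, or the existence of a Virasoro or $\mathfrak{sl}_2$ subalgebra. The theorem has two limits. It does not apply to gradings that are not inner, such as those of loop algebras and quantum tori. It also determines the completion of $L$, but does not list the dense subalgebras that occur.

Section 2 contains the definitions and the two classical results that we quote. The proof is in Section 3 and does not use [M2] or [IM]. We first show, by studying traces on weight spaces, that a module satisfying certain relations of degree $N$ on a large ball of weights has at most $N^\kappa$ weights well inside that ball (Theorem \ref{few}). A counting argument then produces such relations, unless $L$ has a proper subalgebra of finite codimension. The trace identity we start from is an algebraic form of Harish-Chandra's computation of radial components [H]. The counting argument is modelled on the usual proof of Bernstein's inequality [B]. The idea of finding subalgebras of finite codimension in the coadjoint module appears in [M2], and the passage to finitely generated subgroups is taken from [GLZ].

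All vector spaces and algebras are over $\C$. We write $U(L)$ and $S(L)=\bigoplus_kS^k(L)$ for the enveloping and the symmetric algebra of $L$, and $\{\ ,\ \}$ for the Poisson bracket of $S(L)$.

\sect{Weight modules and Lie algebras of Cartan type}

\begin{definition}
An element $d$ of a Lie algebra $L$ is a {\bf grading element} if
$$L=\bigoplus_{\alpha\in\C}L_\alpha,\qquad L_\alpha=\{x\in L\mid[d,x]=\alpha x\},\qquad\dim L_\alpha<\infty.$$
The {\bf index group} of $(L,d)$ is the subgroup $G$ of $\C$ generated by the weights of $L$, that is, by the $\alpha$ with $L_\alpha\ne0$. Its {\bf rank} is $\dim_\Q\Q G$.
\end{definition}

Suppose that $L$ is $\Z^n$-graded with finite dimensional components, and that these are the distinct root spaces of a toral subalgebra. Then a generic element of that subalgebra is a grading element.

An $L$-module $V$ is a {\bf Harish-Chandra module} if it is the direct sum of the weight spaces $V_\lambda=\{v\mid dv=\lambda v\}$ and these are finite dimensional. It is {\bf nontrivial} if $LV\neq0$. For $X\subset\C$ put $V_X=\bigoplus_{\lambda\in X}V_\lambda$. On a finitely generated subgroup of $\C$ we choose a basis, and we write $|\mu|$ for the largest absolute value of a coordinate of $\mu$. This notation never means the modulus of the complex number $\mu$.

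\begin{definition}
A Harish-Chandra module $V$ has {\bf finite growth}, with exponent $c$, if for every $\lambda\in\C$ and every finitely generated subgroup $G'\subset G$,
$$\sum_{\mu\in G',\ |\mu|\le R}\dim V_{\lambda+\mu}=O(R^c)\qquad(R\to\infty).$$
The algebra $L$ has finite growth if its adjoint module does.
\end{definition}

For $G\cong\Z^n$, finite growth of $L$ means that $\dim L_\alpha$ is bounded by a polynomial in $|\alpha|$. If $\rank G<\infty$, every uniformly bounded module has finite growth.

Let $\mathbf W_m$ be the Lie algebra of continuous derivations of $\C[[z_1,\dots,z_m]]$. Let $\mathbf S_m$, $\mathbf H_m$, $\mathbf K_m$ be its subalgebras of divergence free, Hamiltonian and contact vector fields. Let $\mathbf{CS}_m$ and $\mathbf{CH}_m$ be obtained from $\mathbf S_m$ and $\mathbf H_m$ by adjoining the Euler field.

\begin{definition}
An infinite dimensional simple Lie algebra is of {\bf Cartan type}, in $m$ variables, if it is isomorphic to a dense subalgebra of $\mathbf W_m$, $\mathbf S_m$, $\mathbf H_m$ or $\mathbf K_m$.
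\end{definition}

For example, $d_\alpha\mapsto e^{\alpha z}\partial_z$ embeds the centerless algebra $\Vir[G]$ densely in $\mathbf W_1$. Many more examples are given in [DZ] and [OZ]. One of them is the algebra of contact fields for the form ${\rm d}z-p\,{\rm d}x$ with coefficients in $\C[x^{\pm1},p,z]$. It has the grading element $\sqrt2(x\partial_x-p\partial_p)+z\partial_z+p\partial_p$, and the weight $i\sqrt2+j$ has multiplicity $j+2$ for all $i\in\Z$ and $j\ge-1$. So unbounded multiplicities do occur in higher rank.

The following theorem is due to Cartan [C]. For an algebraic proof see Guillemin [G].

\begin{theorem}\label{cartan}
Suppose that an infinite dimensional linearly compact Lie algebra has a maximal open subalgebra of codimension $m$ containing no nonzero ideal. Then it is isomorphic to $\mathbf W_m$, $\mathbf S_m$, $\mathbf H_m$, $\mathbf K_m$, $\mathbf{CS}_m$ or $\mathbf{CH}_m$.
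\end{theorem}

We use it through a well known consequence.

\begin{corollary}\label{codim}
Let $L$ be an infinite dimensional simple Lie algebra and let $0\ne\xi\in L^*$. If the alternating form $\xi([x,y])$ has finite rank $r$, then $L$ is of Cartan type in at most $r$ variables.
\end{corollary}

\begin{proof}
The kernel of the form is a subalgebra of codimension $r$, and $r>0$ since $L=[L,L]$. Let $L^{(0)}$ be a maximal subalgebra containing it, and put $L^{(k+1)}=\{x\in L^{(k)}\mid[L,x]\subset L^{(k)}\}$. These subspaces have finite codimension and form a Lie filtration. Their intersection is an ideal, hence zero. The completion of $L$, with the closure of $L^{(0)}$, satisfies the hypothesis of Theorem \ref{cartan}. It has no closed ideal of codimension one because $L$ is perfect. This excludes $\mathbf{CS}_m$ and $\mathbf{CH}_m$.
\end{proof}

We also need the Nullstellensatz in the following form.

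\begin{theorem}[{[La]}]\label{null}
Let $J$ be an ideal of a polynomial ring over $\C$ in countably many variables. Every polynomial that vanishes at all complex zeros of $J$ has a power in $J$.
\end{theorem}

\sect{Simple Lie algebras with Harish-Chandra modules\\ of finite growth}

Up to and including Lemma \ref{count} we fix a Lie algebra $L$, not necessarily simple, with a grading element $d\ne0$. {\bf We assume that the weights of $L$ lie in a subgroup $G\cong\Z^n$ of $\C$}, and we put $n_0=\dim L_0$. We also fix a Harish-Chandra module $V=V_{\lambda+G}$.

A {\bf word} is a product $x_1\cdots x_k\in U(L)$ of {\bf letters} $x_i\in L_{\alpha_i}$. It has
\begin{itemize}
\item {\bf length} $k$ and {\bf weight} $\sum\alpha_i$;
\item {\bf size} $\sum(1+|\alpha_i|)$;
\item {\bf level} equal to the number of $i$ with $\alpha_i\ne0$.
\end{itemize}
To {\bf merge} two letters is to replace them by their bracket. This lowers the length and increases neither the size nor the level.

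Let $U(k,s)$ be the span of the words of length $\le k$ and size $\le s$. The {\bf symbol} of an element of $U(k,s)$ is its image in $S^k(L)$. Reordering a word only produces merged words. So by the PBW Theorem an element of $U(k,s)$ with zero symbol lies in $U(k-1,s)$.

Call $u\in U(L)$ {\bf $R$-null} if $uV_{\lambda+\mu}=0$ whenever $|\mu|\le R$. The weight components of such an element are $R$-null. If $x\in L_\alpha$, then $xu$ is $R$-null and $[x,u]$ is $(R-|\alpha|)$-null.

Up to and including Theorem \ref{few} we assume the following, for some integers $N\ge2$ and $R$.

\medskip\noindent
{\bf H$(N,R)$:} {\it Every element of $S^N(L_0)$ is the symbol of an $R$-null element of $U(N,2N)$.}
\medskip

It is essential that our estimates are polynomial in $N$. We write $N^{O(1)}$ for a quantity bounded by $N^a$, where {\bf $a$ depends only on $n$ and $n_0$}.

\begin{lemma}\label{width}
A word of weight $0$, length $k$ and size $s$ is the sum of an element of weight $0$ in $U(N-1,s+Nk)$ and an $(R-s-Nk)$-null element.
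\end{lemma}

\begin{proof}
Let $f\in S^N(L)$ be a product of letters of weights $\alpha_1,\dots,\alpha_N$, and put $\sigma=\sum|\alpha_i|$. We claim that $f$ is the symbol of an $(R-\sigma)$-null element of $U(N,2N+\sigma)$.

Choose a basis of $L_0$ containing $d$. We may assume that $f=d^ah_1\cdots h_iy_1\cdots y_j$, where the $h$'s are basis elements other than $d$ and the $y$'s have nonzero weights. We use induction on $(j,i)$ in the lexicographic order. The case $j=0$ is H$(N,R)$.

If $j>0$, let $\alpha$ be the weight of $y_j$ and put $g=d^{a+1}h_1\cdots h_iy_1\cdots y_{j-1}$. Then $\{y_j,g\}$ is $-(a+1)\alpha f$ plus monomials with smaller $(j,i)$ and no larger $\sigma$. Let $u$ be the element that the induction provides for $g$. Then $[y_j,u]$ is an $(R-\sigma)$-null element of $U(N,2N+\sigma)$ with symbol $\{y_j,g\}$. The claim follows.

Now apply the claim to the last $N$ letters of a word of length $k\ge N$ and size $s$. Modulo an $(R-s)$-null element, the word lies in $U(k-1,s+N)$. We repeat this at most $k$ times and take components of weight $0$.
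\end{proof}

For $u\in U(L)$ of weight $0$ define a function $\chi_u$ on $G$ by
$$\chi_u(\mu)=\tr(u|V_{\lambda+\mu}).$$
Let $A=\C[G]$ be the group algebra, with basis $e^\alpha$. The {\bf degree} of $q\in A$ is the largest $|\alpha|$ such that $e^\alpha$ occurs in $q$. We let $A$ and an operator $D$ act on functions on $G$ by
$$(e^\alpha f)(\mu)=f(\mu-\alpha),\qquad (Df)(\mu)=(\lambda+\mu)f(\mu).$$
Then $D\chi_u=\chi_{du}$. Moreover $[D,q]=q'$, where $q\mapsto q'$ is the derivation of $A$ with $(e^\alpha)'=\alpha e^\alpha$. Hence, as operators,
\begin{equation}\label{der}
q^{(j)}=\sum_{i=0}^j(-1)^i\binom ji D^{j-i}qD^i.
\end{equation}

\begin{lemma}\label{trace}
{\rm(a)} If $axb$ is a word of weight $0$ and $x\in L_\alpha$, then
$$(e^\alpha-1)\chi_{axb}=\chi_{[x,a]b}+e^\alpha\chi_{a[x,b]}.$$

{\rm(b)} Suppose that $0\ne q\in A$ has $\tau$ terms and that $e^\beta$ occurs in $q$. Then any function $f$ on $G$ is a linear combination of the functions $e^{-\beta}D^jqD^if$ with $i+j<\tau$.
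\end{lemma}

\begin{proof}
Cyclicity of the trace gives $\chi_{xab}=e^\alpha\chi_{abx}$. Substituting $xab=axb+[x,a]b$ and $abx=axb-a[x,b]$ gives (a).

The exponents occurring in $q$ are distinct complex numbers. By the Vandermonde determinant, $e^\beta$ is a linear combination of $q,q',\dots,q^{(\tau-1)}$. Now (b) follows from \eqref{der}.
\end{proof}

The words on the right side of (a) are obtained by merging $x$ with one of the other letters.

Let $K$ be the field of fractions of $A$. Let $B\subset K$ be the unital subalgebra generated by all $(e^\gamma-1)^{-1}$, $\gamma\ne0$. It contains $e^\gamma/(e^\gamma-1)$, so it is stable under the derivation $'$. Put
$$Q_t=\prod_{0<|\gamma|\le t}(e^\gamma-1).$$

\begin{lemma}\label{elim}
Let $w$ be a word of weight $0$ in which some letters, possibly none, are marked. Suppose that there are fewer than $N$ unmarked letters and that their total size is at most $t$. Then
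$$Q_t^N\chi_w=\sum_v q_v\chi_v,\qquad q_v\in A\cap Q_t^NB,\qquad \deg q_v\le Nt(2t+1)^n.$$
Each word $v$ is obtained from $w$ by merging, and has as many marked letters as $w$. Its unmarked letters lie in $L_0$, and the weight of each marked letter has changed by some $\gamma$ with $|\gamma|\le t$.
\end{lemma}

\begin{proof}
If an unmarked letter has weight $\gamma\ne0$, then $|\gamma|\le t$. Apply Lemma \ref{trace}(a) to this letter, and mark a merged letter when one of its two constituents was marked. This expresses $Q_t\chi_w$ through words with one unmarked letter less, with coefficients $Q_t/(e^\gamma-1)$ and $e^\gamma Q_t/(e^\gamma-1)$. The process stops after fewer than $N$ steps.
\end{proof}

The next lemma is the key step. It lowers the level of a word by means of one fixed element of $A$, however large the weights of the letters are.

Let $\F(k,l;s,\rho)$ be the space spanned by
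\begin{itemize}
\item the functions $e^\beta\chi_w$, where $|\beta|\le\rho$ and $w$ is a word of weight $0$, level $\le k$, length $\le l$ and size $\le s$;
\item all functions that vanish for $|\mu|\le R-\rho$.
\end{itemize}
Multiplication by $q\in A$ raises the parameter $\rho$ by at most $\deg q$. The operator $D$ raises $l$ and $s$ by at most $1$, and leaves $k$ and $\rho$ unchanged. Put $Q=Q_{8N^2}$, so that $\deg Q=N^{O(1)}$.

\begin{lemma}\label{level}
For $1\le k<N$, $s\ge1$ and $\rho\ge0$,
$$Q^{6N^2}\F(k,3N;s,\rho)\subset\F\bigl(k-1,3N;\ s+N^{O(1)},\ \rho+sN^{O(1)}\bigr).$$
\end{lemma}

\begin{proof}
Write $\F_l$ for $\F(k-1,l;s+N^{O(1)},sN^{O(1)})$. The implied exponents will be increased a fixed number of times. After reordering, it suffices to show that $Q^{6N^2}\chi_w\in\F_{3N}$ for
$$w=b\,x_1\cdots x_k$$
of weight $0$, length $\le3N$ and size $\le s$, where $b$ is a word in $L_0$ and the $x_i$ have nonzero weights. Let $\alpha$ be the weight of $x_1$ and put $z=e^\alpha-1$. Note that $|\alpha|\le s$.

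\medskip
{\bf Step 1.} {\it Let $v$ be a word of weight $0$, level $k$, length $\le l\le3N$ and size $\le s+8N^2$. If $v$ has $j$ letters in $L_0$ and a letter of weight $\beta\ne0$, then $(e^\beta-1)^{j+1}\chi_v\in\F_l$.}

Apply Lemma \ref{trace}(a) to that letter. Merging it with a letter of nonzero weight lowers the level. Merging it with a letter in $L_0$ lowers $j$ and keeps a letter of weight $\beta$. Step 1 follows by induction on $j$. In particular,
\begin{equation}\label{z}
z^{3N}\chi_w\in\F_{3N}.
\end{equation}

{\bf Step 2.} {\it Put $q=z^NpQ^N$, where
$$p=\prod_{0<|\gamma|\le8N^2,\ \gamma\ne-\alpha}(e^{\alpha+\gamma}-1)^N.$$
Then $q^{(N)}\chi_w\in\F_{3N}$.}

We have $\deg q=sN^{O(1)}$. For $0\le i\le N$ the word $d^ib$ has length and size at most $4N$. By Lemma \ref{width} it equals some $u_i\in U(N-1,8N^2)$ of weight $0$, modulo an $(R-8N^2)$-null element. Since $x_1\cdots x_k$ has weight $0$,
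$$D^i\chi_w=\chi_{u_ix_1\cdots x_k}\qquad\text{for }|\mu|\le R-8N^2.$$

Mark $x_1,\dots,x_k$ and apply Lemma \ref{elim}. Up to a function vanishing for $|\mu|\le R-N^{O(1)}$, we obtain $Q^ND^i\chi_w=\sum q_v\chi_v$ with $\deg q_v=N^{O(1)}$. The words $v$ have length $\le2N$, level $\le k$ and size $\le s+8N^2$.

If such a word $v$ has level $k$, then all its marked letters have nonzero weights. So it has fewer than $N$ letters in $L_0$, and it has a letter of weight $\alpha+\gamma\ne0$ with $|\gamma|\le8N^2$. As $(e^{\alpha+\gamma}-1)^N$ is a factor of $z^Np$, Step 1 gives $z^Np\chi_v\in\F_{2N}$. The same is trivially true if $v$ has smaller level. Hence $qD^i\chi_w\in\F_{2N}$ for $0\le i\le N$, and Step 2 follows from \eqref{der}.

\medskip
{\bf Step 3.} Modulo $z$ we have $z'\equiv\alpha$, and therefore
$$q^{(N)}\equiv N!\,\alpha^NQ^N\prod_{0<|\gamma|\le8N^2,\ \gamma\ne-\alpha}(e^\gamma-1)^N.$$
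Since $\alpha\neq0$, the right side divides $Q^{2N}$. Thus $Q^{2N}=a_1q^{(N)}+a_2z$ with $a_1,a_2\in A$. Exact division by $z$ does not increase the degree, so we can take $a_1$ and $a_2$ of degree $sN^{O(1)}$. Raising to the power $3N$ gives
$$Q^{6N^2}=a_3q^{(N)}+a_2^{3N}z^{3N},$$
again with coefficients of degree $sN^{O(1)}$. The lemma follows from Step 2 and \eqref{z}.
\end{proof}

Write $f\approx g$ if $f(\mu)=g(\mu)$ for $|\mu|\le R-N^{O(1)}$. We now obtain two systems of differential equations, on the torus $\operatorname{Spec}A$, for the traces of $U(L_0)$. The first has no poles on the torus. The coefficients of the second are bounded at infinity.

\begin{lemma}\label{system}
There is a column $\Phi$ of $\nu=N^{O(1)}$ functions, with first entry $\chi_1$, which has the following properties.

{\rm(a)} $D\Phi\approx X\Phi$ for a matrix $X$ over $A$ of degree $N^{O(1)}$.

{\rm(b)} $qD\Phi\approx(qY)\Phi$ for some $0\ne q\in A$ and a matrix $Y$ over $B$. Here $qY$ is a matrix over $A$, and $q$ and $qY$ have degree $N^{O(1)}$.
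\end{lemma}

\begin{proof}
Let $P=Q^{6N^3}$, let $\tau=N^{O(1)}$ be its number of terms, and put $l=3N+\tau$. Let $\Phi$ consist of the $\chi_b$, where $b$ runs over the PBW monomials of length $\le l$ in a basis of $L_0$. There are at most $(l+1)^{n_0}=N^{O(1)}$ of them.

Let $w$ be a word in $L_0$ of length $\le l+\tau$. By Lemma \ref{width},
$$\chi_w\in\F(N-1,3N;N^{O(1)},N^{O(1)}).$$
Apply Lemma \ref{level} $N-1$ times. Each application adds $N^{O(1)}$ to $s$, so $s$ remains $N^{O(1)}$ throughout. Each application therefore adds only $N^{O(1)}$ to $\rho$. We get
$$P\chi_w\in\F(0,3N;N^{O(1)},N^{O(1)}).$$
Now let $\chi_b$ be an entry of $\Phi$. By Lemma \ref{trace}(b), $D\chi_b$ is a linear combination of functions $e^{-\beta}D^jP\chi_{d^{i+1}b}$ with $i+j<\tau$ and $|\beta|\le\deg P$. So $D\chi_b\in\F(0,l;N^{O(1)},N^{O(1)})$. Words of level $0$ lie in $U(L_0)$, and (a) follows.

For (b), apply Lemma \ref{width} to the words $db$. Then apply Lemma \ref{elim} with no marked letters and $t=(l+1)(N+1)$, and take $q=Q_t^N$.
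\end{proof}

\begin{theorem}\label{few}
There is an integer $\kappa\ge1$, depending only on $n$ and $n_0$, with the following property. If {\rm H}$(N,R)$ holds, then $V$ has at most $N^\kappa$ weights $\lambda+\mu$ with $|\mu|\le R-N^\kappa$.
\end{theorem}

\begin{proof}
We use the notation of Lemma \ref{system}. For a row $v\in K^\nu$ put $\nabla v=v'+vX$. This operator preserves $A^\nu$ and raises degrees by at most $\deg X$. So if $v\in A^\nu$, and both $\deg v$ and $i$ are $N^{O(1)}$, then
\begin{equation}\label{nabla}
\deg\nabla^iv=N^{O(1)},\qquad D^i(v\Phi)\approx(\nabla^iv)\Phi.
\end{equation}

Let $M$ be the smallest $\nabla$-stable $K$-subspace of $K^\nu$ containing the rows of $q(X-Y)$. It is spanned by the images of these rows under $\nabla^i$, $0\le i<\nu$. Choose a basis of $M$ among these images, and let $Z$ be the matrix with these rows. Then $\deg Z=N^{O(1)}$, and $Z\Phi\approx0$ by Lemma \ref{system} and \eqref{nabla}.

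Choose a set $I$ of columns such that $Z_I$ is square and $\delta=\det Z_I\ne0$. Define
$$\pi(v)=\delta v-v_I\adj(Z_I)Z.$$
(If $M=0$, take $\delta=1$ and $\pi(v)=v$.) The $K$-linear map $\pi$ has kernel $M$. Its matrix has entries in $A$, of degree at most some $\rho=N^{O(1)}$. Since $Z\Phi\approx0$,
\begin{equation}\label{delta}
\delta v\Phi\approx0\quad\text{for all }v\in M\cap A^\nu\text{ of degree }N^{O(1)}.
\end{equation}

Let $v_0=\tilde v_0=(1,0,\dots,0)$, and define
$$v_{i+1}=\nabla v_i\in A^\nu,\qquad\tilde v_{i+1}=\tilde v_i'+\tilde v_iY\in B^\nu.$$
We have $v_{i+1}-\tilde v_{i+1}=\nabla(v_i-\tilde v_i)+\tilde v_i(X-Y)$. By induction $v_i-\tilde v_i\in M$, so $\pi(v_i)=\pi(\tilde v_i)$ for all $i$.

We claim that $\deg\pi(v_i)\le\rho$ for every $i$. Let $\varepsilon$ be plus or minus a coordinate function on $G$. For $0\ne a\in A$ let $\deg_\varepsilon a$ be the maximum of $\varepsilon$ on the exponents of $a$. Then $-\deg_\varepsilon$ extends to a valuation of $K$. Since $\deg_\varepsilon(e^\gamma-1)\ge0$, we have $\deg_\varepsilon\le0$ on $B$. Hence $\deg_\varepsilon\le\rho$ on the entries of $\pi(\tilde v_i)$. These entries lie in $A$ and $\varepsilon$ is arbitrary, which proves the claim.

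Thus all $\pi(v_i)$ lie in a complex vector space of dimension $\nu(2\rho+1)^n$. So there is a nonzero complex polynomial $f$ of degree $N^{O(1)}$ with $v=f(\nabla)v_0\in M$. All $\nabla^iv$ lie in $M\cap A^\nu$. By \eqref{nabla} and \eqref{delta},
$$\delta D^if(D)\chi_1\approx0$$
for every $i$ less than the number of terms of $\delta$. Lemma \ref{trace}(b) now gives $f(D)\chi_1\approx0$. This means that
$$f(\lambda+\mu)\dim V_{\lambda+\mu}=0\qquad\text{for }|\mu|\le R-N^{O(1)}.$$
As $f$ has $N^{O(1)}$ roots, the theorem is proved.
\end{proof}

From now on we no longer assume H$(N,R)$, and we fix $\kappa$ as in Theorem \ref{few}. For a given $R$, let $\NN_R(s)$ be the set of the symbols of the $(R-s)$-null elements of $U(k,s)$, for all $k$. Its elements of any fixed degree form a vector space, and it increases with $s$. Moreover,
\begin{equation}\label{stable}
f\in\NN_R(s),\ x\in L_\alpha\quad\Longrightarrow\quad xf,\ \{x,f\}\in\NN_R(s+1+|\alpha|).
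\end{equation}

\begin{lemma}\label{count}
Suppose that $V$ has finite growth with exponent $c$, and let $r>c(\kappa+1)$ be a positive integer. Let $y_1,\dots,y_{2r}\in L$ be weight vectors, and put $\Delta=\det([y_i,y_k])\in S^{2r}(L)$. Then there is a constant $C$ such that, for all large $j$,
$$\Delta^{2j}\in\NN_R(Cj),\qquad\text{where }R=j^{\kappa+1}.$$
\end{lemma}

\begin{proof}
We may assume that $\Delta\ne0$, so that the $y_i$ are linearly independent. There are at least $j^{2r}/(2r)!$ ordered monomials of length $\le j$ in the $y_i$. Each of them maps $\bigoplus_{|\mu|\le R}V_{\lambda+\mu}$ into the corresponding sum of radius $R+O(j)$. The space of all such linear maps has dimension $O(R^{2c})=o(j^{2r})$. So for large $j$ a nontrivial linear combination of the monomials is $R$-null. Its leading part is a nonzero homogeneous polynomial
$$g\in\C[y_1,\dots,y_{2r}]\cap\NN_R(C_1j)$$
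of degree $e\le j$, with $C_1$ independent of $j$.

Let $(a_{ki})$ be the adjugate of the matrix $([y_i,y_k])$. The derivation $\theta_k=\sum_ia_{ki}\{y_i,\cdot\}$ of $S(L)$ acts on $\C[y_1,\dots,y_{2r}]$ as $\Delta\,\partial/\partial y_k$. Hence, for a homogeneous $h\in\C[y_1,\dots,y_{2r}]$ and $f=\Delta^th$,
$$\Delta\,\theta_k(f)-t\,\theta_k(\Delta)f=\Delta^{t+2}\,\frac{\partial h}{\partial y_k}.$$
By \eqref{stable}, if $\Delta^th\in\NN_R(s)$, then $\Delta^{t+2}\partial h/\partial y_k\in\NN_R(s+C_2)$. Here $C_2$ depends only on the $y_i$.

Some partial derivative of $g$ of order $e$ is a nonzero constant. Therefore $\Delta^{2e}\in\NN_R(C_1j+C_2e)$. It remains to multiply by $\Delta^{2(j-e)}$ and to use \eqref{stable} again.
\end{proof}

We now allow any index group of finite rank.

\begin{theorem}\label{orbit}
Let $L$ be an infinite dimensional Lie algebra with a grading element, whose index group $G$ has finite rank $n$. Put $n_0=\dim L_0$. Suppose that $L$ has a nontrivial Harish-Chandra module $V$ of finite growth with exponent $c$. Let $r$ be an integer with
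$$r>\max\{c(\kappa+1),\,2n_0^2\}.$$
Then there is $\xi\in L^*$ such that $\xi(L_0)\ne0$ and the form $\xi([x,y])$ has rank less than $2r$.
\end{theorem}

\begin{proof}
Suppose that there is no such $\xi$. Choose a basis of $L$ consisting of weight vectors. It is countable. Let $J\subset S(L)$ be the ideal generated by the determinants $\det([y_i,y_k])$, for all choices of $2r$ basis vectors $y_i$. An alternating matrix of rank at least $2r$ has a nonzero principal minor of order $2r$. So every zero of $J$ in $L^*$ gives a form of rank less than $2r$, and hence vanishes on $L_0$. By Theorem \ref{null}, there are an integer $N_1\ge1$ and finitely many of these determinants, $\Delta_1,\dots,\Delta_p$, such that
\begin{equation}\label{ideal}
S^{N_1}(L_0)\subset\Delta_1S(E)+\dots+\Delta_pS(E).
\end{equation}
Here $E$ is a finite sum of weight spaces of $L$. We choose it to contain $L_0$, the vectors $y_i$ defining $\Delta_1,\dots,\Delta_p$, and their brackets. We also arrange that $Ev\ne0$ for some weight vector $v\in V_\lambda$. Let $L'$ be the subalgebra generated by $E$.

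\medskip
{\bf Step 1:} {\it $U(L')v$ is finite dimensional.}

Let $G'\cong\Z^n$ be a subgroup of $G$ containing the weights of $E$. We apply the preceding results to $L_{G'}$ and $V_{\lambda+G'}$. Let $j$ be large and put $R=j^{\kappa+1}$. Raising \eqref{ideal} to the power $2jp$ gives
$$S^{2jpN_1}(L_0)\subset\Delta_1^{2j}S(E)+\dots+\Delta_p^{2j}S(E).$$
The cofactors can be taken homogeneous of degree $O(j)$. By Lemma \ref{count} and \eqref{stable}, there is an integer $C\ge2pN_1$, independent of $j$, such that
$$S^{2jpN_1}(L_0)\subset\NN_R(N),\qquad\text{where }N=Cj.$$
Multiplying by elements of $L_0$ we get $S^N(L_0)\subset\NN_R(2N)$. This is H$(N,R-2N)$.

Now $N^\kappa=O(j^\kappa)=o(R)$. By Theorem \ref{few}, for large $j$ the module $V$ has only $o(R)$ weights $\lambda+\mu$ with $\mu\in G'$ and $|\mu|\le R/2$.

Suppose that $U(L')v$ were infinite dimensional. Then for every $R$ some word in letters from $E$ would send $v$ to a nonzero vector of weight $\lambda+\mu$ with $|\mu|>R/2$. Apply its letters one at a time. The weight moves in steps of bounded length, so we meet at least a fixed positive multiple of $R$ different weights with $|\mu|\le R/2$. This contradiction proves Step 1.

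\medskip
{\bf Step 2.} By Step 1 and $Ev\ne0$, the algebra $L'$ has a nonzero finite dimensional quotient. So it has a finite dimensional quotient $\mathfrak s$ which is simple or $1$-dimensional. Since $\ad d$ is diagonalizable on $L'$, the image $\mathfrak s_0$ of $L_0$ is the centralizer of the image of $d$. Thus $\mathfrak s_0\neq0$, and $\rank\mathfrak s\le n_0$ if $\mathfrak s$ is simple. A finite dimensional simple Lie algebra of rank $k$ has dimension at most $4k^2$. In either case $\dim\mathfrak s\le4n_0^2<2r$.

Take a linear form on $\mathfrak s$ that is nonzero on $\mathfrak s_0$, and pull it back to $\xi\in(L')^*$. Then $\Delta_1,\dots,\Delta_p$ vanish at $\xi$, while $\xi(L_0)\ne0$. This contradicts \eqref{ideal}.
\end{proof}

Theorem \ref{orbit} and Corollary \ref{codim} now give our main result.

\begin{theorem}\label{main}
Let $L$ be an infinite dimensional simple Lie algebra with a grading element, and let $G$ be its index group.

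{\rm(a)} If $\rank G<\infty$ and $L$ has finite growth, then $L$ is of Cartan type.

{\rm(b)} If $\rank G<\infty$ and $L$ has a nontrivial Harish-Chandra module of finite growth, with exponent $c$, then $L$ is of Cartan type. The number of variables is bounded in terms of $\rank G$, $\dim L_0$ and $c$.

{\rm(c)} Let $G$ be arbitrary, and suppose that $L_{G'}$ has finite growth for every finitely generated subgroup $G'$. Then every finite set $I$ of weights of $L$ lies in a finitely generated subgroup $G'$ such that $L_{G'}$ has a simple quotient of Cartan type into which $L_I$ maps injectively.
\end{theorem}

\begin{proof}
Part (b) follows from Theorem \ref{orbit} and Corollary \ref{codim}. Part (a) is the case of the adjoint module.

For (c) we follow [GLZ, Lemmas 3.1 and 3.2]. Put $n_0=\dim L_0$, and enlarge $I$ so that $0\in I$ and $\dim L_I>4n_0^2$. For $\alpha\in I$, the linear maps $L_\alpha\to L_0$ induced by $U(L)$ form a finite dimensional space. So there is a finitely generated subgroup $G'\supset I$ such that all these maps are induced by $U(L_{G'})$.

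As $L$ is simple, any nonzero $x\in L_\alpha$ with $\alpha\in I$ is sent to $d$ by one of these maps. An ideal of $L_{G'}$ containing $d$ contains every weight space of nonzero weight. It also contains $L_0$, by the simplicity of $L$ and because $0\in I$. Ideals of $L_{G'}$ are graded, so every proper ideal has zero components in the weights $\alpha\in I$. The sum of all proper ideals has the same property.

The quotient of $L_{G'}$ by this sum is therefore simple, and $L_I$ maps into it injectively. Its dimension exceeds $4n_0^2$, while the centralizer of $d$ in it has dimension $n_0$. Hence it is infinite dimensional, and (a) applies.
\end{proof}

\noindent{\bf Remark.} The growth hypothesis cannot be dropped. An indecomposable symmetrizable Kac-Moody algebra of indefinite type with invertible Cartan matrix is simple and has a grading element. It contains a nonabelian free Lie algebra [K2, Corollary 11.12], whereas $\mathbf W_m$ satisfies a polynomial identity [R]. So it is not of Cartan type. By Theorem \ref{main}(b), it has no nontrivial Harish-Chandra module of finite growth.

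\bigskip
\begin{center}{\bf REFERENCES}\end{center}
\begin{description}
\item{[B]} I. N. Bernstein, The analytic continuation of generalized functions with respect to a parameter, {\it Funct. Anal. Appl.}, 6(1972), 273-285.

\item{[BF]} Y. Billig and V. Futorny, Classification of irreducible representations of Lie algebra of vector fields on a torus, {\it J. Reine Angew. Math.}, 720(2016), 199-216.

\item{[BI]} Y. Billig and K. Iohara, Classification of simple cuspidal modules over a lattice Lie algebra of Witt type, arXiv:1809.04548.

\item{[C]} E. Cartan, Les groupes de transformations continus, infinis, simples, {\it Ann. Sci. \'Ecole Norm. Sup.}, 26(1909), 93-161.

\item{[CLY]} H. Chen, M. Liu and Y. Yang, Finite conformal models and the Kac--van de Leur conjecture, arXiv:2611.29212.

\item{[DZ]} D. \v Z. Djokovi\'c and K. Zhao, Generalized Cartan type $W$ Lie algebras in characteristic zero, {\it J. Algebra}, 195(1997), 170-210.

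\item{[G]} V. Guillemin, Infinite dimensional primitive Lie algebras, {\it J. Differential Geom.}, 4(1970), 257-282.

\item{[GLZ]} X. Guo, R. Lu and K. Zhao, Classification of irreducible Harish-Chandra modules over generalized Virasoro algebras, arXiv:math/0607614.

\item{[H]} Harish-Chandra, The characters of semisimple Lie groups, {\it Trans. Amer. Math. Soc.}, 83(1956), 98-163.

\item{[IM]} K. Iohara and O. Mathieu, Classification of simple Lie algebras on a lattice, {\it Proc. London Math. Soc.}, 106(2013), 508-564; arXiv:1107.2082.

\item{[K1]} V. G. Kac, Simple irreducible graded Lie algebras of finite growth, {\it Math. USSR-Izv.}, 2(1968), 1271-1311.

\item{[K2]} V. G. Kac, {\it Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

\item{[La]} S. Lang, Hilbert's Nullstellensatz in infinite-dimensional space, {\it Proc. Amer. Math. Soc.}, 3(1952), 407-410.

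\item{[LX]} R. Lu and Y. Xue, Classification of simple Harish-Chandra modules over the generalized Witt algebras, arXiv:2308.02822.

\item{[LZ]} R. Lu and K. Zhao, Classification of irreducible weight modules over higher rank Virasoro algebras, {\it Adv. Math.}, 206(2006), 630-656.

\item{[M1]} O. Mathieu, Classification of Harish-Chandra modules over the Virasoro Lie algebra, {\it Invent. Math.}, 107(1992), 225-234.

\item{[M2]} O. Mathieu, Classification of simple graded Lie algebras of finite growth, {\it Invent. Math.}, 108(1992), 455-519.

\item{[M3]} O. Mathieu, Weakly Noetherian Lie algebras and the Sierra-Walton conjecture, arXiv:2605.18116.

\item{[OZ]} J. M. Osborn and K. Zhao, Generalized Cartan type $K$ Lie algebras in characteristic $0$, {\it Comm. Algebra}, 25(1997), 3325-3360.

\item{[R]} Yu. P. Razmyslov, {\it Identities of algebras and their representations}, Transl. Math. Monographs 138, Amer. Math. Soc., 1994.
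\end{description}

\end{document}
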